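\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{tw}{Theorem}[section]
\newtheorem{lm}[tw]{Lemma}
\newtheorem{pr}[tw]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[tw]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fv}{\mathfrak{v}}

\title{On spectral multiplicity of von Neumann special flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that over almost every rotation of the circle, and over every rotation of bounded type, all special flows under piecewise absolutely continuous roof functions with non-zero sum of jumps have simple spectrum. The number, positions and sizes of the jumps are arbitrary. Over any irrational rotation the same holds when no signed sum of the jumps vanishes, and also for almost every position of the discontinuities.
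\end{abstract}

\section{Introduction}

A \emph{von Neumann flow} is a special flow $\cT=(T_t)_{t\in\R}$ over an irrational rotation $R_\alpha$ of $\T=\R/\Z$ under a roof function
\begin{equation}\label{roof}
f(x)=g(x)+\sum_{l=1}^k d_l\{x-\beta_l\},\qquad \inf f>0,\qquad A:=\sum_{l=1}^k d_l\neq0 ,
\end{equation}
where $g$ is absolutely continuous on $\T$, the points $\beta_l$ are distinct and $d_l\ne0$. These flows go back to J.~von Neumann \cite{vN}, and their spectral type is fairly well understood. They are weakly mixing \cite{vN,ILM}, and K.~Fr\k{a}czek and M.~Lema\'nczyk showed that their spectrum is singular \cite{FL04}. For mild mixing see \cite{FL06}, and for non-isomorphism and spectral disjointness within the class see \cite{KS2,Sh}.

The multiplicity has been harder to reach. A.~Kanigowski and A.~Solomko \cite{KS} proved that for $k=1$ and $g\in C^1$ the flow does not have local rank one, so the classical estimates through towers \cite{Ch,Ki} do not apply. They asked whether the multiplicity is finite, and its determination is Question~4 in the survey \cite{KL}. The closest earlier result is due to M.~Guenais \cite{Gu}. It bounds the multiplicity of the operators $u\mapsto e^{isf}\,u\circ R_\alpha$ by a quantity that grows with $|s|$. The growth is real: for $f(x)=\{x\}$ and $s=2\pi n\neq0$ the multiplicity is $|n|$. Since the flow involves all frequencies $s$, and each discontinuity cuts its towers further, one might expect large multiplicity. Our main result says otherwise.

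\begin{tw}\label{main}
The flow $\cT$ has simple spectrum in each of the following cases:
\begin{enumerate}[(i)]
\item for some $a$, the continued fraction of $\alpha$ contains arbitrarily long blocks of partial quotients not exceeding $a$;
\item $\sum_l\varepsilon_ld_l\ne0$ for every non-zero $\varepsilon\in\{-1,0,1\}^k$;
\item $(\beta_1,\dots,\beta_k)$ lies in a certain subset of $\T^k$ of full measure, which depends only on $\alpha$ and $k$.
\end{enumerate}
\end{tw}

Condition (i) holds for almost every $\alpha$ and for all $\alpha$ of bounded type. For these rotations the multiplicity of \emph{every} von Neumann flow is therefore equal to one. We do not settle the case in which (i), (ii) and (iii) fail simultaneously.

Here is the idea of the proof. As in \cite{Ch}, multiplicity gives two functions with orthogonal cyclic spaces and the same spectral measure. We magnify them near a typical frequency $s$ while renormalizing the rotation. In the limit we obtain a pair with the same two properties for a twisted linear flow on a marked torus, and this pair is \emph{piecewise smooth} (Proposition~\ref{blow}). We call such pairs dark, by analogy with the dark subspaces of H.~Maassen and B.~K\"ummerer \cite{MK}. The main work is to show that in case (i) there are no dark pairs (Proposition~\ref{rigid}). For this we study the jumps of kernels that are orthogonal to all powers of a weighted rotation. Shifting a kernel far into the future or far into the past imposes two different linear relations at each discontinuity. A dimension count shows that both relations must hold, and together they force the jumps to vanish.

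\section{Basic definitions}

The letters $c,C$ denote positive constants which may change from line to line.

\subsection{Special flows}

We rescale time so that $\int f=1$, and write $f^{(m)}$, $m\in\Z$, for the Birkhoff sums of $f$. For a circle-valued $\varphi$, the symbol $\varphi^{(m)}$ denotes the corresponding product. The flow acts on $X=\{(x,\tau):0\le\tau<f(x)\}$ with Lebesgue measure. We lift functions on $X$ to $\R^2$ by $F(x,\tau)=F(T_\tau(x,0))$. The lifts are the functions invariant under the deck transformations
\begin{equation}\label{deck}
(x,\tau)\mapsto\bigl(x+m\alpha+j,\ \tau-f^{(m)}(x)\bigr),\qquad m,j\in\Z .
\end{equation}
The spectrum is \emph{simple} if $L^2(X)$ is a single cyclic space.

\subsection{Configurations}

A \emph{configuration} consists of a lattice $\Lambda\subset\R^2$ of covolume one, marked points $p_1,\dots,p_k\in\R^2/\Lambda$, and non-zero weights $d_l$ with $A=\sum d_l\ne0$. We denote it by its measure
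$$\omega=A\,\mathrm{Leb}-\sum_ld_l\sum_{p\in p_l+\Lambda}\delta_p ,$$
which has mass zero on $\R^2/\Lambda$. Configurations converge if their lattices and marked points do. We write $\omega(x,x';t,t')$ for the measure of $(x,x']\times(t,t']$, with the usual signs if the endpoints are reversed. The maps $S_q(x,t)=(qx,t/q)$, $q>0$, act on configurations.

The roof \eqref{roof} defines a configuration $\omega_f$ with lattice $\Lambda_\alpha=\{(m\alpha+j,-m):m,j\in\Z\}$ and marked points $(\beta_l,\frac12)$. It satisfies
\begin{equation}\label{sums}
f^{(m)}(x')-f^{(m)}(x)=\omega_f(x,x';0,m)+g^{(m)}(x')-g^{(m)}(x).
\end{equation}

\begin{df}
A configuration is \emph{reduced} if its marked points are distinct and $\Lambda$ is the whole group of periods of $\omega$. It is \emph{tame} if the closure of its $S_q$-orbit is compact and consists of reduced configurations.
\end{df}

In a tame configuration no two atoms lie on a horizontal or vertical line. Otherwise $S_q$ would contract their difference, and either the lattice would degenerate or two marked points would merge.

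\begin{lm}\label{tame}
If $\alpha$ satisfies (i), then some limit $\omega=\lim S_{q_n}\omega_f$, $q_n\to\infty$, is as a measure the image of a tame configuration under a homothety.
\end{lm}

\begin{proof}
By (i), $S_q\Lambda_\alpha$ stays in a fixed compact set during arbitrarily long intervals of $\log q$. Hence the limit set of $S_q\omega_f$ contains a compact minimal set. On it, each closed invariant condition $p_l=p_m$ holds everywhere or nowhere. We merge coinciding points and discard those of total weight zero; some remain because $A\ne0$. The atoms are then uniformly separated. The index of $\Lambda$ in the group of periods $\Lambda^*$ is at most $k$, invariant and upper semicontinuous. So it is constant, and $\Lambda^*$ varies continuously. It remains to normalize $\Lambda^*$ to covolume one.
\end{proof}

We write lattice vectors as $\lambda=(w,-h)$. There is a unique $\Lambda$-periodic function $\Phi_\lambda$ of mean zero such that
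\begin{equation}\label{Phi}
\begin{aligned}
\Phi_\lambda(x',t)-\Phi_\lambda(x,t)&=\omega(x,x';t,t+h),\\
\Phi_\lambda(x,t')-\Phi_\lambda(x,t)&=\omega(x,x+w;t,t').
\end{aligned}
\end{equation}
Indeed, $\omega(0,x;0,h)+\omega(x,x+w;0,t)$ satisfies \eqref{Phi}. Its increment under a vector of $\Lambda$ is constant. That increment is also the measure of two rectangles moving with $(x,t)$, so it has mean zero and vanishes.

For $w>0$ and $1\le l\le k$ put
$$b_0(\lambda,s)=\int_{\R^2/\Lambda}e^{is\Phi_\lambda},\qquad
b_l(\lambda,s)=\int_{-w}^0e^{is\Phi_\lambda(p_l+(y,0^-))}\,dy ,$$
where $0^-$ means the limit from below.

\begin{lm}\label{span}
Let $\omega$ be tame. For all $s\in\R$ outside a countable set, $e^{isd_l}\ne1$ for all $l$, all the numbers $b_0(\lambda,s)$ are non-zero, and the vectors $(b_l(\lambda,s))_{l=1}^k$, where $\lambda\in\Lambda$ and $w>0$, span $\C^k$.
\end{lm}

We call such $s$ \emph{good} for $\omega$. The lemma is proved in Section~\ref{sspan}.

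\subsection{Dark sections}

For $s\in\R$ and a period $\lambda=(w,-h)$ of $\omega$ let
$$M_\lambda u(x,t)=e^{is\omega(0,x;0,h)}u(x+w,t-h).$$
If $\mu=(w',-h')$ is another period, then $M_\lambda M_\mu=e^{is\omega(0,w;0,h')}M_{\lambda+\mu}$. The identity $\Phi_\lambda(\mu)=\Phi_\lambda(0)$ reads $\omega(0,w;0,h')=\omega(0,w';0,h)$. So these operators commute with each other. They also commute with vertical translations.

\begin{df}
An \emph{$s$-section} is a function $u\in L^2_{loc}(\R^2,\C^2)$ which is a joint eigenfunction of all $M_\lambda$, $\lambda\in\Lambda$, with unimodular eigenvalues (we allow $u=0$). It is \emph{dark} if the $2\times2$ matrix
$$\mathbf C(t)=\int_{\R^2/\Lambda}u(x,y+t)\,u(x,y)^*\,dx\,dy$$
is scalar for all $t$. It is \emph{piecewise smooth} if finitely many vertical lines through atoms of $\omega$ cut each bounded rectangle into pieces on which $u$ is smooth up to the boundary.
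\end{df}

\section{Proof of Theorem~\ref{main}}

The proof rests on two propositions.

\begin{pr}\label{blow}
Suppose that the spectrum of $\cT$ is not simple and that $S_{q_n}\omega_f\to\omega$, $q_n\to\infty$. Translate $\omega$ so that no marked point lies on the line $x=0$ or on a line $t=h$, $(w,-h)\in\Lambda$. Let $Z\subset\R$ be countable and let $I_0$ be a bounded open interval. Then there are $s\notin Z$ and $\C^2$-valued distributions $\cF_x$ in the variable $t\in\R$, defined for all but countably many $x$, such that:
\begin{enumerate}[(a)]
\item $\cF_{x'}=e^{isA(x'-x)t}\cF_x$ on $(-L,L)$ whenever $[x,x']\times[-L,L]$ contains no atom of $\omega$;
\item for each $\chi\in C_c^\infty(\R)$, the function $u_\chi(x,t)=\cF_x(\chi(\cdot-t))$ is a dark piecewise smooth $s$-section, with eigenvalues independent of $\chi$;
\item for some $\chi$, $u_\chi$ is not almost everywhere zero on $I_0\times\R$.
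\end{enumerate}
\end{pr}

\begin{pr}\label{rigid}
Let $\omega$ be a configuration whose measure is homothetic to a tame one. For all $s$ outside a countable set, every dark piecewise smooth $s$-section is zero.
\end{pr}

We postpone their proofs and first deduce the theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
Case (i) follows at once from Lemma~\ref{tame} and the two propositions. In the other cases we may thus assume that $\alpha$ has unbounded partial quotients. Fix a sequence $q_n$ of denominators of $\alpha$ with $q_n\|q_n\alpha\|\to0$. By Weyl's theorem, for almost every $(\beta_l)$ the sequence $(q_n\beta_l)_l$ accumulates at $0\in\T^k$. This is the set in (iii).

Pass to a subsequence along which $S_{q_n}\omega_f\to\omega$, and along which all $q_n\beta_l\to0$ in case (iii). The limit lattice has a basis $(0,-1)$, $(1,*)$. The marked points have abscissas $y_l=\lim q_n\beta_l$ modulo $1$, up to a common translation. Hence $\omega(0,x;0,1)=\phi(x)-\phi(0)$, where $\phi(x)=\sum d_l\{x-y_l\}$.

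Consider the graph whose vertices are the one-sided limits of $\phi$ at the points $y_l$, with one edge for each of the distinct points $y_l$, joining the two limits there. A cycle would give a vanishing signed sum of jumps, so in case (ii) there are no cycles. In case (iii) there is a single edge, of length $|A|$. In both cases some vertex $v$ has degree one. Thus $v$ is the limit of $\phi$ at exactly one endpoint of exactly one component $I_0$ of $\T\setminus\{y_l\}$. Let $Z$ be the set of $s$ such that $s(v-v')\in2\pi\Z$ for some other vertex $v'$.

Suppose that the spectrum is not simple and apply Proposition~\ref{blow}. By (b) with $\lambda=(0,-1)$,
$$\cF_x=\sum_{j\in\Z}c_j(x)e^{i\xi_j(x)t},\qquad \xi_j(x)=\xi_0+s\phi(x)+2\pi j .$$
By (a), $c_j(x)$ is a constant vector $c_{I,j}\in\C^2$ on each component $I$. So the correlation matrix of $u_\chi$ is the Fourier transform of the density $|sA|^{-1}|\int\chi(t)e^{i\xi t}dt|^2\,D(\xi)$, where
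$$D(\xi)=\sum_{I,j}c_{I,j}c_{I,j}^*\,\mathbf 1_{\xi_j(I)}(\xi).$$
By darkness the step function $D$ is scalar. Its jump at $\xi_0+sv+2\pi j$ is $\pm c_{I_0,j}c_{I_0,j}^*$. A scalar $2\times2$ matrix of rank at most one is zero. Hence $c_{I_0,j}=0$ for all $j$, contrary to (c).
\end{proof}

\subsection{Proof of Proposition~\ref{blow}}

Write $q=q_n$. The image of the base circle is $1/q$-dense in $\R^2/S_q\Lambda_\alpha$. So any translation of $\omega$ can be realized by moving the origin of $\T$, depending on $n$. We suppress this from the notation.

Eigenvalues of an ergodic flow are simple. Hence the spectral theorem gives $F\in L^2(X,\C^2)$ and a continuous probability measure $\sigma$ such that
$$\int_X (F\circ T_t)\,F^*=\int e^{-it\xi}d\sigma(\xi)\cdot\mathrm{Id}.$$
After a spectral projection and a normalization, $\sigma$ is carried by a compact set $E$ disjoint from $Z$.

We use two geometric facts. First, $f^{(m)}/m\to1$ uniformly. So in the coordinates $(x,t)$ given by $(x/q,qt)$, the maps \eqref{deck} converge uniformly to the translations by $\Lambda$, and bounded sets cover $X$ a bounded number of times. Second, if $m/q\to t$ and the boundary of $[x,x']\times[0,t]$ contains no marked point, then
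\begin{equation}\label{shear}
f^{(m)}(x'/q)-f^{(m)}(x/q)\to\omega(x,x';0,t).
\end{equation}
This follows from \eqref{sums} once the terms with $g$ are seen to tend to zero. For $g\in C^1$ this is unique ergodicity. In general approximate $g'$ in $L^1$, using that the intervals $[x/q,x'/q]+j\alpha$, $|j|\le|m|$, have bounded overlap.

\smallskip
\textit{Step 1. Estimates.} Put
$$U_n(\chi;s,x)=\sqrt q\int\chi(t)e^{isqt}F(x/q,qt)\,dt,\qquad
N_n(s)^2=\int\frac{q\,d\sigma(\xi)}{1+q^2(\xi-s)^2}.$$
The measures $N_n^2\,ds$ have mass $\pi$ and concentrate near $E$. Plancherel's theorem gives
\begin{equation}\label{planch}
\int|U_n(\chi;s,x)|^2ds=2\pi\int|\chi(t)|^2|F(x/q,qt)|^2dt .
\end{equation}
Moreover,
\begin{equation}\label{W}
U_n(\chi(\cdot-t);s,x)=e^{isqt}W(x/q,qt),\qquad
W=\sqrt q\int\chi(y)e^{isqy}F\circ T_{qy}\,dy .
\end{equation}
By the spectral theorem, $\|W\|_2\le C(\|\chi\|_1+\|\chi'\|_1)N_n(s)$. Apply this to $\chi$ and $\chi'$ and use the Sobolev inequality in $t$. For $\chi$ supported in $[-L,L]$ we get
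\begin{equation}\label{bound}
\int_{-L}^L|U_n(\chi;s,x)|^2dx\le C_L\|\chi\|_{C^2}^2N_n(s)^2 .
\end{equation}

Let $I$ be a bounded open interval with no atom in $I\times[-L,L]$, and let $\chi\in C_c^\infty(-L,L)$. We claim that
\begin{equation}\label{err}
U_n(\chi;s,x')-U_n(\chi;s,x)-isA\int_x^{x'}U_n(t\chi;s,y)\,dy\longrightarrow0
\end{equation}
in $L^2(ds\,dx\,dx')$, for $s$ in any bounded interval and $x,x'\in I$. This holds for every $F\in L^2$. By \eqref{planch} it suffices to treat smooth $F$ with compact support in the interior of the region under the graph of $f$. For such $F$, \eqref{shear} gives
$$F(y/q,qt)-F\bigl(x/q,\,qt-A(y-x)t\bigr)\to0$$
for almost all $x,y\in I$ and $|t|<L$. The same is true of $\partial_\tau F$. Hence
$$F(x'/q,qt)-F(x/q,qt)+At\int_x^{x'}\partial_\tau F(y/q,qt)\,dy\to0$$
boundedly almost everywhere. Now \eqref{planch} and an integration by parts in $t$ give \eqref{err}.

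\smallskip
\textit{Step 2. Choice of the frequency.} Fix $\chi_0\ne0$. By \eqref{planch} and unique ergodicity (again approximating $F$ in $L^2$), $\int\!\!\int_{I_0}|U_n(\chi_0;s,x)|^2dx\,ds$ has a positive limit. In view of \eqref{bound}, the inequality
\begin{equation}\label{low}
\int_{I_0}|U_n(\chi_0;s,x)|^2dx\ge cN_n(s)^2
\end{equation}
holds on a set of $s$ of $N_n^2ds$-measure at least $c$.

Consider countably many triples $(L,I,\chi)$: $L$ is an integer, $I$ is a maximal interval in $(-L,L)$ as above, and $\chi$ runs through a $C^2$-dense set. By Markov's inequality and a diagonal argument we can choose $s_n$ satisfying \eqref{low} with two more properties. The distance from $s_n$ to $E$ tends to zero, and for each triple the $L^2(I^2)$-norm of \eqref{err} at $s_n$ is $o(N_n(s_n))$. By \eqref{bound}, the last property extends to all $\chi$. We may assume that $s_n\to s\in E$.

\smallskip
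\textit{Step 3. The limit.} By \eqref{bound} and \eqref{err}, $U_n(\chi;s_n,\cdot)/N_n(s_n)$ is within $o(1)$ in $L^2(I)$ of a sequence bounded in $H^1(I)$. So along a subsequence it converges \emph{strongly} in $L^2_{loc}(\R)$ for every $\chi$. Call the limit $\cF_x(\chi)$. On $I$ it belongs to $H^1$, depends continuously on $\chi$, and satisfies $\partial_x\cF_x(\chi)=isA\,\cF_x(t\chi)$. This proves (a), which implies that $u_\chi$ is piecewise smooth. Property (c) follows from \eqref{low}.

Let $u_n$ be the function \eqref{W} at $s_n$, divided by $N_n(s_n)$. Then $u_n\to u_\chi$ in $L^2_{loc}(\R^2)$, and $\partial_tu_n$ is bounded in $L^2_{loc}$. Invariance of $W$ under \eqref{deck} means that
$$u_n\bigl(x,\,t+f^{(m)}(x/q)/q\bigr)=e^{is_nf^{(m)}(x/q)}\,u_n\bigl(x+q(m\alpha+j),\,t\bigr).$$
Pass to a subsequence along which the constants $e^{is_nf^{(m)}(0)}$ converge for the approximants of each $\lambda\in\Lambda$. By \eqref{shear}, $u_\chi$ is an $s$-section.

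Finally, take $\psi\in C_c(\R^2)$ whose $\Lambda$-translates sum to $1$. Its images under the rescaled maps \eqref{deck} sum to $1+o(1)$ uniformly. Therefore
$$\mathbf C(t)=\lim\int\psi(x,y)\,u_n(x,y+t)u_n(x,y)^*
=\lim\frac{e^{is_nqt}}{N_n(s_n)^2}\int_X(W\circ T_{qt})W^*,$$
and the matrices on the right are scalar. \qed

\subsection{Proof of Proposition~\ref{rigid}}

The original flow plays no further role, and we reuse the letters $\alpha,k,d_l,\beta_l,A$.

\smallskip
\textit{Step 1. Reduction to a weighted rotation.} Let $\Lambda^*$ be the group of periods of $\omega$. Decompose the dark section $u$ into finitely many joint eigenfunctions of the $M_\lambda$, $\lambda\in\Lambda^*$. They are piecewise smooth and lie in mutually orthogonal spaces invariant under vertical translations.

Make a linear change of variables $(x,t)\mapsto(c_1x,c_2t+c_3x)$, $c_1,c_2>0$, that takes $\Lambda^*$ to some $\Lambda_\alpha$. Multiply $u$ by $e^{-is\Gamma(x)}$, where $\Gamma(x)$ is the signed $\omega$-measure of the triangle over $(0,x]$ going from the old horizontal axis to the new one. This turns each $M_\lambda$ into a constant multiple of the corresponding operator for the image of $\omega$. The components of $u$ now satisfy
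\begin{equation}\label{circ}
u_\vartheta(x,t+n)=\vartheta(\lambda)\,\varphi^{(n)}(x)\,u_\vartheta(x+w,t),\qquad\lambda=(w,-n)\in\Lambda_\alpha .
\end{equation}
Here $\varphi=e^{is\phi}$ and $\phi(x)=\sum d_l\{x-\beta_l\}$, where the $\beta_l$ and $d_l$ are the abscissas and weights of the atoms in $(0,1]^2$. The $\vartheta$ are distinct characters of $\Lambda_\alpha$ whose ratios have finite order.

The configuration $\omega_\phi$ differs from a tame one by a vertical shear and vertical displacements of the marked points. Both disappear under $S_q$ as $q\to\infty$. Hence $\alpha$ has bounded type, the orbits $O_l=\beta_l+\Z\alpha$ are distinct, and $S_{q_\nu}\omega_\phi\to\omega_\infty$ for some $q_\nu\to\infty$ and some tame $\omega_\infty$. None of this depends on $s$. \emph{From now on $s$ is good for $\omega_\infty$.}

For $\lambda=(w,-h)$ in the lattice of $\omega_\infty$ with $w>0$, choose $\lambda_\nu=(w_\nu,-n_\nu)\in\Lambda_\alpha$ with $S_{q_\nu}\lambda_\nu\to\lambda$. By \eqref{sums}, $\varphi^{(n_\nu)}(x)=\kappa_\nu e^{is\Phi_{\lambda_\nu}(x,0)}$ with $|\kappa_\nu|=1$. Also $\Phi_{\lambda_\nu}\circ S_{q_\nu}^{-1}\to\Phi_\lambda$ boundedly almost everywhere. We claim that
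\begin{equation}\label{weak}
\bar\kappa_\nu\varphi^{(n_\nu)}\to b_0(\lambda,s)\ \text{ weakly in }L^2(\T),\qquad
\bar\kappa_\nu q_\nu\int_{\beta_l-w_\nu}^{\beta_l}\varphi^{(n_\nu)}\to b_l(\lambda,s).
\end{equation}
Put $\rho_w(x)=\varphi(x+w)\overline{\varphi(x)}$. Then
\begin{equation}\label{rho}
\varphi^{(n)}\circ R_\alpha=\rho_w\varphi^{(n)}\qquad\text{if } w\equiv n\alpha \pmod 1.
\end{equation}
Since $\rho_{w_\nu}\to1$ in $L^2$, all weak limits are constant. The constant is found by integrating over the fundamental domain $[0,1]^2$, on which $\Phi_{\lambda_\nu}(x,t)-\Phi_{\lambda_\nu}(x,0)\to0$ in measure. The second limit holds because the segment of integration lies just below a marked point, and in $\omega_\infty$ no other atom lies on the horizontal line through that point.

By \eqref{circ} and \eqref{weak}, on the space of functions of type $\vartheta$ the vertical translation by $n_\nu$ is weakly asymptotic to the scalar $\kappa_\nu\vartheta(\lambda_\nu)b_0(\lambda,s)$, and $b_0(\lambda,s)\neq0$. If $\lambda$ runs through a basis, then so does $\lambda_\nu$ for large $\nu$. So for two distinct characters these scalars have different limits along some subsequence. Hence the corresponding spaces have mutually singular spectral types, and each $u_\vartheta$ is dark. Multiplying by a character of $\R^2$, which preserves darkness, we may assume that $u$ itself satisfies \eqref{circ} with $\vartheta=1$.

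\smallskip
\textit{Step 2. Kernels.} Let $O=\bigcup_lO_l$. A \emph{kernel} is a function $K(x',x)$ on $\T^2$ which is smooth up to the boundary on the rectangles cut out by finitely many lines $x'=\mathrm{const}\in O$ and $x=\mathrm{const}\in O$. It is \emph{null} if
$$\cC_n(K):=\int_\T\varphi^{(n)}(x)K(x+n\alpha,x)\,dx=0\qquad\text{for all }n\in\Z .$$
For signs $\epsilon',\epsilon$ let $K^{\epsilon'\epsilon}_{l,j}$ be the limit of $K$ as $x'\to(\beta_l+j\alpha)^{\epsilon'}$ and $x\to(\beta_l+j\alpha)^{\epsilon}$. Put
$$J_l(K)=\sum_{j\in\Z}\bigl(K^{++}_{l,j}-K^{--}_{l,j}\bigr),\qquad J=(J_1,\dots,J_k).$$
Thus $J_l(K)$ is the total jump of $K(x,x)$ along $O_l$. The following lemma is proved in Section~\ref{sker}.

\begin{lm}\label{null}
If $K$ is a null kernel, then $J(K)=0$.
\end{lm}

Consider the matrix of kernels $\mathbf K_t(x',x)=\int_0^1u(x',y+t)u(x,y)^*dy$. By \eqref{circ}, $\cC_n(\mathbf K_t)=\mathbf C(t+n)$, which is scalar. So by Lemma~\ref{null} the matrix $J_l(\mathbf K_t)$ is scalar for all $l$ and $t$.

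\smallskip
\textit{Step 3. A rank one argument.} Fix $l$. Put $u^\pm(y)=u(\beta_l^\pm,y)$ and $z_l=\varphi(\beta_l^+)/\varphi(\beta_l^-)=e^{-isd_l}\ne1$. By \eqref{circ}, the functions $u^\pm$ are bounded, $u^+=z_lu^-$ for large positive $y$, and $u^+=u^-$ for large negative $y$. Hence $u^-=u_>+u_<$ and $u^+=z_lu_>+u_<$, where $u_>$ vanishes near $-\infty$ and $u_<$ vanishes near $+\infty$. Using \eqref{circ} again,
\begin{align*}
J_l(\mathbf K_t)&=\int_\R\bigl(u^+(y+t)u^+(y)^*-u^-(y+t)u^-(y)^*\bigr)dy\\
&=(z_l-1)\mathbf p(t)+(\bar z_l-1)\mathbf p(-t)^*,
\end{align*}
where $\mathbf p(t)=\int u_>(y+t)u_<(y)^*dy$. The matrix $\mathbf p$ vanishes near $-\infty$, so it is scalar near $+\infty$. Thus $p_{12}$, $p_{21}$ and $p_{11}-p_{22}$ are bounded and compactly supported.

The Laplace transform $\hat{\mathbf p}$ is a column times a row, so its determinant vanishes:
$$(\hat p_{11}+\hat p_{22})^2=(\hat p_{11}-\hat p_{22})^2+4\hat p_{12}\hat p_{21}.$$
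The right side has bounded $L^1$-norm on the lines $\mathrm{Re}=\varepsilon$ as $\varepsilon\to0^+$. By Plancherel's theorem $p_{11}+p_{22}\in L^2(\R)$. Hence $t\mapsto J_l(\mathbf K_t)$ is square integrable.

For $t=n+t'$ with $0\le t'<1$ we have $\mathbf K_t(x,x)=\varphi^{(n)}(x)\mathbf K_{t'}(x+n\alpha,x)$. The distributional derivative of this function has integral zero, so
$$isAn\,\mathbf C(t)=-\sum_lJ_l(\mathbf K_t)+O(1).$$
Therefore $\mathbf C\in L^2(\R)$. But \eqref{weak} gives $|\mathbf C(n_\nu+t)|\to|b_0(\lambda,s)|\,|\mathbf C(t)|$ for every $t$. By Fatou's lemma $\mathbf C=0$, so $u=0$. \qed

\subsection{Proof of Lemma~\ref{null}}\label{sker}

Put $B=sA\ne0$. If $K$ is null, then so are
$$K^*(x',x)=\overline{K(x,x')}\qquad\text{and}\qquad K^{[n]}(x',x)=\varphi^{(n)}(x')K(x'+n\alpha,x),$$
because $\cC_m(K^*)=\overline{\cC_{-m}(K)}$ and $\cC_m(K^{[n]})=\cC_{m+n}(K)$. Define linear functionals
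\begin{align*}
G_l(K)&=\sum_{j\le0}\bigl(K^{+-}_{l,j}-K^{--}_{l,j}\bigr)+z_l\sum_{j>0}\bigl(K^{+-}_{l,j}-K^{--}_{l,j}\bigr),\\
Q_l(K)&=G_l(K)+z_l\overline{G_l(K^*)} .
\end{align*}
Note that
\begin{equation}\label{adj}
J_l(K^*)=\overline{J_l(K)},\qquad Q_l(K^*)=z_l\overline{Q_l(K)} .
\end{equation}
We shall show that $Q=J$ on null kernels. Since $z_l\ne1$, \eqref{adj} then gives $J=0$.

\smallskip
\textit{Claim 1. Let $K$ be null and $J(K)=0$. Then there is a piecewise continuous $\psi$, with finitely many jumps, all in $O$, such that}
$$K(x,x)=\psi(x+\alpha)-\psi(x),\qquad G_l(K)=(z_l-1)\psi\bigl((\beta_l+\alpha)^-\bigr).$$
\textit{Moreover, $Q(K)=0$.}

The function $K(x,x)$ has mean zero, and its total jump along each orbit is zero. Subtracting the coboundary of a piecewise linear function makes it continuous, with Fourier coefficients $O(m^{-2})$. Since $\sum m^{-2}\|m\alpha\|^{-1}<\infty$ for $\alpha$ of bounded type, we obtain $\psi$. We fix its additive constant by
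\begin{equation}\label{norm}
iB\int\psi=\int\partial_{x'}K(x,x)\,dx .
\end{equation}
Take $n=n_\nu$ and $w=w_\nu$ as in \eqref{weak}. By \eqref{rho},
$$\int\varphi^{(n)}(x)\bigl[K(x+w,x)-\rho_w(x)\psi(x+\alpha)+\psi(x)\bigr]dx=0 .$$
Remove the \emph{gaps} $(\beta_l+j\alpha-w,\beta_l+j\alpha)$, where $j$ runs over a fixed finite range which contains $0$ and accounts for all discontinuities. Outside the gaps $\rho_w=e^{iBw}$, and the bracket equals
$$w\bigl(\partial_{x'}K(x,x)-iB\psi(x+\alpha)\bigr)+O(w^2).$$
By \eqref{weak} and \eqref{norm}, this part contributes $o(w)$.

On the gap with indices $(l,j)$ the bracket tends to $K^{+-}_{l,j}-K^{--}_{l,j}$, with the extra term $-(z_l-1)\psi((\beta_l+\alpha)^-)$ when $j=0$. By \eqref{rho}, the integral of $\varphi^{(n)}$ over this gap is, up to $o(w)$, its integral over the gap $(l,0)$ times $1$ if $j\le0$, and times $z_l$ if $j>0$. Multiplying by $\bar\kappa_\nu q_\nu$ and using \eqref{weak}, we get
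$$\sum_l\Bigl[G_l(K)-(z_l-1)\psi\bigl((\beta_l+\alpha)^-\bigr)\Bigr]b_l(\lambda,s)=0$$
for every $\lambda$ with positive abscissa. As $s$ is good, each bracket vanishes.

Finally, $\int(\partial_{x'}+\partial_x)K(x,x)\,dx=-\sum_l J_l(K)=0$. So $\bar\psi$ satisfies \eqref{norm} for $K^*$, and
$$Q_l(K)=\bigl((z_l-1)+z_l(\bar z_l-1)\bigr)\psi\bigl((\beta_l+\alpha)^-\bigr)=0 .$$

\smallskip
Call a kernel \emph{normal} if it is smooth off the lines $x'=\beta_l$ and $x=\beta_l$. For every null $K$ there is a normal null kernel with the same $J$. Indeed, multiply $K$ by a smooth cutoff in $x'-x$, equal to $1$ near $0$ and with small support; the result is still null. Split it into a smooth part and pieces $K'$ supported near points $(\beta_l+j\alpha,\beta_l+j\alpha)$. Replace each piece by
$$\varphi^{(j)}(x')\overline{\varphi^{(j)}(x)}\,K'(x'+j\alpha,x+j\alpha).$$
This changes neither $J$ nor any $\cC_n$.

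\smallskip
\textit{Claim 2. Let $K$ be normal and $n>0$. Then $Q(K^{[n]})=J(K^{[n]})$. If moreover $K$ is null and $J(K^{[n]})=0$, then for $w\equiv n\alpha$ there is a continuous $\Psi$ on $\T$ with}
\begin{equation}\label{cob}
K(x+w,x)=\rho_w(x)\Psi(x+\alpha)-\Psi(x).
\end{equation}

Fix $l$, put $z=z_l$, and write $Y^{\epsilon'\epsilon}_j=(K^{[n]})^{\epsilon'\epsilon}_{l,j}$. For $j>0$ and for $j<-n$ all four limits agree. For $j<0$ they do not depend on $\epsilon$. For $-n<j\le0$ we have $Y_j^{+\epsilon}=zY_j^{-\epsilon}$. Hence each term of
$$Q_l(K^{[n]})=\sum_{j\le0}\bigl(Y_j^{+-}-Y_j^{--}+z(Y_j^{-+}-Y_j^{--})\bigr)$$
equals $Y_j^{++}-Y_j^{--}$. This is the first assertion.

For the second, take $\psi$ from Claim~1 for $K^{[n]}$, and let $\psi_j^\pm$ be its one-sided limits at $\beta_l+j\alpha$. Then $Y_j^{\pm\pm}=\psi^\pm_{j+1}-\psi_j^\pm$, so $\psi$ can jump only for $-n<j\le0$. Also
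$$G_l(K^{[n]})=\sum_{j<0}(Y_j^{++}-Y_j^{--})+(z-1)Y_0^{--}=\psi_0^+-\psi_0^-+(z-1)(\psi_1^--\psi_0^-).$$
By Claim~1 this equals $(z-1)\psi_1^-$, so $\psi_0^+=z\psi_0^-$. Since $Y_j^{++}=zY_j^{--}$ for $-n<j<0$, we get $\psi_j^+=z\psi_j^-$ for all $-n<j\le0$. Thus $\Psi=\overline{\varphi^{(n)}}\psi$ is continuous, and \eqref{rho} gives \eqref{cob}.

\smallskip
Fix $\lambda$ with $w>0$ and $h>0$. Then $n_\nu\to+\infty$, $w_\nu>0$, and $n_\nu w_\nu$ is bounded.

\smallskip
\textit{Claim 3. Let $K_\nu\to K$ in a finite-dimensional space of normal null kernels, and suppose that $J(K_\nu^{[n_\nu]})=0$. Then $J(K)=0$.}

We drop the index $\nu$ from $n$ and $w$. Put $H(x)=K_\nu(x+w,x)$ and take $\Psi$ from \eqref{cob}. We have $J_l(K_\nu)=H(\beta_l^+)-H((\beta_l-w)^-)+O(w)$, and $\rho_w=e^{iBw}$ at both of these points. So it suffices to prove that $\int_Id\Psi\to0$ uniformly over intervals $I$ of length $w$.

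For piecewise smooth $v$ let $\Theta(v)=\int v\,\varphi^{(n)}d\Psi$. This Riemann--Stieltjes integral exists because $\Psi$ is continuous. Let $\eta=\varphi^{(n)}H'$, where $H'$ is the pointwise derivative. The function $\rho_w$ is piecewise constant, so differentiating \eqref{cob} and using \eqref{rho} gives
$$(e^{2\pi im\alpha}-1)\,\hat\Theta(m)=\hat\eta(m),\qquad m\in\Z .$$
In particular $\hat\eta(0)=0$. Now $H'$ converges in $L^2$ to the derivative of $K(x,x)$. By \eqref{weak} and $b_0(\lambda,s)\neq0$, this derivative has mean zero. We show that
\begin{equation}\label{Sigma}
\Sigma:=\sum_{m\ne0}\frac{|\hat\eta(m)|}{\|m\alpha\|\,(n+|m|)}\longrightarrow0 .
\end{equation}
The function $\eta$ is bounded and has variation $O(n)$, so $\sum_{|m|\ge N}|\hat\eta(m)|^2\le Cn/N$. The points $m\alpha$, $|m|\le N$, are $c/N$-separated. Fix a large $D$. By the Cauchy--Schwarz inequality on dyadic blocks, the terms with $|m|>Dn$ contribute $O(D^{-1/2})$. So do the terms with $|m|\le Dn$ and $\|m\alpha\|\ge D^2/n$. There remain $O(D^3)$ terms, each $O(|\hat\eta(m)|)$. For these $m$ the functions $\varphi^{(n)}e^{-2\pi imx}$ are asymptotically $R_\alpha$-invariant in $L^2$, so their weak limits are constant. Hence $\hat\eta(m)\to0$ uniformly in such $m$, and \eqref{Sigma} follows.

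A primitive of $\Theta$ is continuous. So Fej\'er's theorem gives $\Theta(v)=\sum\hat\Theta(m)\hat v(-m)$ whenever this series converges absolutely. For $v=\overline{\varphi^{(n)}}$ we have $|\hat v(m)|\le Cn/(n+|m|)$, whence
$$0=\int_\T d\Psi=\hat\Theta(0)\int\overline{\varphi^{(n)}}+O(n\Sigma).$$
By \eqref{weak}, $\hat\Theta(0)=o(n)$. For $v=\overline{\varphi^{(n)}}\mathbf 1_I$ we have $\|v\|_1\le C/n$ and variation $O(1)$, so $|\hat v(m)|\le C/(n+|m|)$. Therefore $\int_Id\Psi=O(|\hat\Theta(0)|/n+\Sigma)\to0$.

\smallskip
\textit{Final step.} Let $\Pi\subset\C^k$ be the image under $J$ of the space of null kernels. Choose a space $\mathcal W$ of normal null kernels which $J$ maps isomorphically onto $\Pi$. By Claim~3 and compactness of the unit sphere of $\mathcal W$, for $n=n_\nu$ large the map $K\mapsto J(K^{[n]})$ is injective on $\mathcal W$. It takes values in $\Pi$, so it is onto $\Pi$.

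Given any null $K'$, choose $K\in\mathcal W$ with $J(K^{[n]})=J(K')$. Claim~1 applied to $K'-K^{[n]}$ and Claim~2 give
$$Q(K')=Q(K^{[n]})=J(K^{[n]})=J(K').$$
By \eqref{adj} the lemma follows. \qed

\subsection{Proof of Lemma~\ref{span}}\label{sspan}

All the functions $b_l(\lambda,\cdot)$ are entire, and $b_0(\lambda,0)=1$. So it is enough to find a $k\times k$ minor of the matrix $(b_l(\lambda,s))_{\lambda,\,l\geq1}$ that is not identically zero in $s$. Fix lifts $p_l\in\R^2$, and let $P$ be the set of atoms. Subscripts $x,t$ denote coordinates.

Call a pair $(l,r)$ \emph{admissible} for $\lambda$ if $r\in P-p_l$ and $-r$ lies in the closed rectangle with diagonal $[0,\lambda]$ and sides parallel to the axes. On the segment that defines $b_l$, the function $\Phi_\lambda$ is piecewise affine with slope $Ah\ne0$. Its break points, endpoints included, are the points $p_l+(r_x,0)$ with $(l,r)$ admissible. Hence $isAh\,b_l(\lambda,s)$ is a sum of terms
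$$\pm\exp\bigl(is(\Phi_\lambda(p_l+(r_x,0))+\delta)\bigr).$$
There are one or two terms for each admissible pair, and exactly one for $r=0$. The numbers $\delta$ lie in a finite set independent of $\lambda$.

Suppose that all minors vanish. Finite exponential sums in $s$ form an integral domain. So there are such sums $\gamma_l(s)$, say with $\gamma_1\neq0$, for which $\sum_l\gamma_l(s)b_l(\lambda,s)\equiv0$ for all $\lambda$. The terms coming from the pair $(1,0)$ must cancel against others. Hence there is a finite set $\Delta$ such that every $\lambda$ with $w>0$ has an admissible pair $(l,r)\ne(1,0)$ with
\begin{equation}\label{coinc}
\Phi_\lambda(p_1+\zeta)-\Phi_\lambda(p_1)\in\Delta,\qquad\zeta=p_l-p_1+(r_x,0).
\end{equation}
Write $r=p_m-p_l+\mu$ with $\mu\in\Lambda$. The following two claims contradict this, because an open cone has positive density in $\Lambda$.

\smallskip
\textit{Claim 1. There is an open cone in $\{w>0\}$ such that, for all large $\lambda$ in it, the pair in \eqref{coinc} belongs to a fixed finite set and $(l,m)\ne(1,1)$.}

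The numbers $\lambda_t\mu_x$, $\lambda,\mu\in\Lambda$, are not all rational. Choose a $\Q$-linear map $\fv\colon\R\to\Q$ with $\fv(1)=0$ such that $\Omega(\lambda,\mu)=\fv(\lambda_t\mu_x)$ is not identically zero. Since $\lambda_t\mu_x-\lambda_x\mu_t\in\Z$, the form $\Omega$ is symmetric. Extend it to a real bilinear form
$$\Omega(\lambda,\mu)=a_1\lambda_x\mu_x+a_2(\lambda_x\mu_t+\lambda_t\mu_x)+a_3\lambda_t\mu_t .$$
We check that $a_2\ne0$. Let $N$ be the form $\lambda_t\mu_x$. In standard coordinates $\operatorname{tr}(\operatorname{adj}(\Omega)N)=-a_2$, and the same holds in a basis of $\Lambda$. In that basis $\Omega=\fv(N)$ is a rational matrix. Applying $\fv$ gives $\fv(-a_2)=2\det\Omega=2(a_1a_3-a_2^2)$. If $a_2=0$, then $a_1a_3=0$, and the kernel of $\Omega$ is a coordinate axis. This is impossible, since the kernel is spanned by a lattice vector.

As $a_2\neq0$, the polynomial $y(a_1+a_2y)(a_2+a_3y)$ is positive at some $y$. For $\lambda$ in a narrow cone around $(1,y)$, the linear form $\Omega(\lambda,\cdot)$ then has a strict sign on the closed quadrant containing $\lambda$, minus the origin. So
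\begin{equation}\label{def}
|\Omega(\lambda,r)|\ge c|\lambda||r|\qquad\text{for all admissible }(l,r).
\end{equation}

Replace $\zeta$ by a bounded representative $\zeta'$ modulo $\Lambda$. By \eqref{Phi}, the difference in \eqref{coinc} is $A(h\zeta'_x+w\zeta'_t)-\sum_jn_jd_j$. Here $n_j$ is the signed number of points of $p_j+\Lambda$ in two rectangles, of sizes $\zeta'_x\times h$ and $w\times\zeta'_t$. The horizontal and vertical flows on $\R^2/\Lambda$ are uniquely ergodic, so $n_j=h\zeta'_x+w\zeta'_t+o(|\lambda|)$ uniformly. Divide by $A$ and apply $\fv$. Since $\sum d_j=A$ and $\fv$ vanishes on integers, \eqref{coinc} gives
$$\fv(h\zeta_x+w\zeta_t)=o(|\lambda|).$$
On the other hand,
$$\fv(h\zeta_x+w\zeta_t)=-\Omega(\lambda,\mu)+\fv\bigl(h(p_m-p_1)_x+w(p_l-p_1)_t\bigr).$$
The last term is additive in $\lambda$, so the right side is $-\Omega(\lambda,r)+O(|\lambda|)$. It is exactly $-\Omega(\lambda,r)$ if $l=m=1$. Now \eqref{def} proves the claim.

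\smallskip
\textit{Claim 2. For a fixed pair with $(l,m)\ne(1,1)$, the set of $\lambda$ satisfying \eqref{coinc} has density zero in $\Lambda$.}

Put $D_\lambda(y)=\Phi_\lambda(y+\zeta)-\Phi_\lambda(y)$ for $y\in\R^2/\Lambda$. By \eqref{Phi},
$$D_{\lambda+\lambda'}(y)=D_\lambda(y)+D_{\lambda'}\bigl(y+(\lambda_x,0)\bigr).$$
So $D$ is a cocycle of step functions over the uniquely ergodic action $y\mapsto y+(\lambda_x,0)$ of $\Lambda$. We use a standard invariant measure argument. If the claim fails, the normalized counting measures on the points $(p_1+(\lambda_x,0),D_\lambda(p_1))$, with $\lambda$ in large balls, have a non-zero vague limit $\mathfrak m$ on $\R^2/\Lambda\times\R$. Its projection to the torus is at most Lebesgue measure, and $\mathfrak m$ is invariant under the skew product.

Let $m_\theta$ be the density of the projection of $e^{i\theta a}d\mathfrak m(y,a)$. Then
$$m_\theta(y+(\lambda_x,0))=e^{i\theta D_\lambda(y)}m_\theta(y).$$
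So $|m_\theta|$ is constant, and it is non-zero for small $\theta$. For such $\theta$ it follows that $e^{i\theta D_\lambda}\to1$ in measure whenever $w\to0$ or $h\to0$, because $(w,0)\equiv(0,h)$ modulo $\Lambda$.

If $l\ne1$, then $\zeta$ is $p_l-p_1$ plus a horizontal vector, and we let $q\to0$. If $l=1$, then $m\ne1$ and $\zeta$ is congruent to $p_m-p_1$ plus a vertical vector, and we let $q\to\infty$. Along a subsequence $S_q\omega$ converges to a tame configuration $\omega'$ with lattice $\Lambda'$. Moreover $S_q\zeta$ converges, modulo the lattices, to the difference $\zeta''\notin\Lambda'$ of two distinct marked points.

Each $\lambda'=(w',-h')\in\Lambda'\setminus\{0\}$ is a limit of vectors $S_q\lambda$ with $w\to0$ or $h\to0$. As $\theta$ was any small number, we conclude that the function $\Phi_{\lambda'}$ of $\omega'$ is almost everywhere invariant under translation by $\zeta''$. Apply $\partial_x\partial_t$ and use \eqref{Phi}. The finitely supported measure $\omega'(\cdot+\zeta'')-\omega'$ on $\R^2/\Lambda'$ is then invariant under translation by $(0,h')$. This translation has infinite order, so the measure is zero. Thus $\zeta''$ is a period of $\omega'$, which is impossible because $\omega'$ is reduced. \qed

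\section{Concluding remarks}

Simple spectrum implies that the commutant of the Koopman representation is abelian. So, for the flows in Theorem~\ref{main}, the centralizer is abelian and the Markov operators of all self-joinings commute. Condition (ii) is automatic for $k=1$, so the flows of infinite rank in \cite{KS} also have simple spectrum.

A von Neumann flow with non-simple spectrum, if one exists, must be exceptional in three ways. For every $a$, the partial quotients of $\alpha$ larger than $a$ occur with bounded gaps. The jumps satisfy a relation with coefficients $0,\pm1$. Finally, the positions are resonant: for every limit $\phi$ arising in the proof of Theorem~\ref{main} in which no jump cancels, the associated graph has no vertex of degree one. We expect that no such flow exists, but the arguments above do not exclude it.

\begin{thebibliography}{99}
\bibitem{Ch} R.~V.~Chacon, \emph{Approximation and spectral multiplicity}, in: Contributions to Ergodic Theory and Probability, Lecture Notes in Math. 160, Springer, 1970.
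\bibitem{FL04} K.~Fr\k{a}czek, M.~Lema\'nczyk, \emph{A class of special flows over irrational rotations which is disjoint from mixing flows}, Ergodic Theory Dynam. Systems 24 (2004).
\bibitem{FL06} K.~Fr\k{a}czek, M.~Lema\'nczyk, \emph{On mild mixing of special flows over irrational rotations under piecewise smooth functions}, Ergodic Theory Dynam. Systems 26 (2006).
\bibitem{Gu} M.~Guenais, \emph{Une majoration de la multiplicit\'e spectrale d'op\'erateurs associ\'es \`a des cocycles r\'eguliers}, Israel J. Math. 105 (1998).
\bibitem{ILM} A.~Iwanik, M.~Lema\'nczyk, C.~Mauduit, \emph{Piecewise absolutely continuous cocycles over irrational rotations}, J. London Math. Soc. 59 (1999).
\bibitem{KL} A.~Kanigowski, M.~Lema\'nczyk, \emph{Spectral theory of dynamical systems}, arXiv:2006.11616.
\bibitem{KS} A.~Kanigowski, A.~Solomko, \emph{On rank of von Neumann special flows}, Ergodic Theory Dynam. Systems 38 (2018).
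\bibitem{KS2} A.~Kanigowski, A.~Solomko, \emph{On isomorphism problem for von Neumann flows with one discontinuity}, Israel J. Math. 226 (2018).
\bibitem{Ki} J.~L.~King, \emph{Joining-rank and the structure of finite rank mixing transformations}, J. Analyse Math. 51 (1988).
\bibitem{MK} H.~Maassen, B.~K\"ummerer, \emph{Purification of quantum trajectories}, arXiv:quant-ph/0505084.
\bibitem{vN} J.~von Neumann, \emph{Zur Operatorenmethode in der klassischen Mechanik}, Ann. of Math. 33 (1932).
\bibitem{Sh} M.~Sheng, \emph{Spectral orthogonality of special flows}, arXiv:2511.20825.
\end{thebibliography}

\end{document}
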